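\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem*{conj}{Strong finiteness conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\BC{\mathbb C}
\def\BK{\mathbb K}
\def\BF{\mathbb F}
\def\BN{\mathbb N}
\def\BQ{\mathbb Q}
\def\BZ{\mathbb Z}
\def\CS{\mathcal S}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\al{\alpha}
\def\Ch{\mathbf{Ch}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}

\title{On the Strong Finiteness Conjecture for Kauffman Bracket Skein Modules}
\author{Claude}
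\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the generic Kauffman bracket skein module of every compact oriented 3-manifold is finitely generated over the polynomial algebra of some pants decomposition of the boundary. This proves Detcherry's strong finiteness conjecture, in the form stated by Belletti and Detcherry. The proof goes through roots of 1, where the Chebyshev homomorphism turns the problem into one about actions on trees.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

\subsection{Kauffman bracket skein modules}
Put $R=\BC[t^{\pm1}]$ and $\BK=\BC(t)$. The skein module $\CS(M)$ of an oriented 3-manifold $M$, due to Przytycki \cite{Pr} and Turaev \cite{Tu}, has one generator over $R$ for each isotopy class of framed links in $M$, the empty link $\emptyset$ included. The relations are
$$ L=tL_+ + t^{-1}L_-, \qquad L\sqcup U=-(t^2+t^{-2})L,$$
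where $L_\pm$ are the two smoothings of a crossing of $L$, and $U$ is a trivially framed unknot in a ball missing $L$. We call $\CS_\BK(M)=\CS(M)\otimes_R\BK$ the {\em generic} skein module.

For an oriented surface $\Sigma$, stacking makes $\CS(\Sigma):=\CS(\Sigma\times[-1,1])$ an algebra, and $\CS(M)$ is a left module over $\CS(\partial M)$. Disjoint simple closed curves $c_1,\dots,c_d$ on $\partial M$ commute, so they give an action of the polynomial algebra $\BK[c_1,\dots,c_d]$ on $\CS_\BK(M)$.

By a {\em pants decomposition} of a closed oriented surface we mean a maximal collection of disjoint, non-trivial, pairwise non-isotopic simple closed curves. It has no curve on a sphere, one curve on a torus, and $3g-3$ curves on a component of genus $g\ge2$.

\subsection{Finiteness conjectures}
Witten conjectured that $\CS_\BK(M)$ is finite-dimensional when $M$ is closed. This was proved by Gunningham, Jordan and Safronov \cite{GJS}; see \cite{BD2,Be} for effective versions. For manifolds with boundary, Detcherry \cite{De} proposed several conjectures of increasing strength. The weakest one is now a theorem.

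\begin{theorem}[Jordan--Romaidis \cite{JR}] \label{thm.JR}
For every compact oriented 3-manifold $M$, the module $\CS_\BK(M)$ is finitely generated over $\CS_\BK(\partial M)$.
\end{theorem}

The strong conjecture replaces the non-commutative algebra $\CS_\BK(\partial M)$ by a commutative subalgebra of half the dimension. We use the formulation of Belletti and Detcherry \cite{BD1}, who point out that it is stronger than \cite[Conjecture 3.3]{De}.

\begin{conj}
For every compact oriented 3-manifold $M$ there are disjoint, non-trivial, pairwise non-parallel simple closed curves $c_1,\dots,c_d$ on $\partial M$ such that $\CS_\BK(M)$ is finitely generated over $\BK[c_1,\dots,c_d]$.
\end{conj}

Strong finiteness was known for exteriors of two-bridge knots and links \cite{Le2,LT}, exteriors of torus knots \cite{Ma}, and some Seifert manifolds \cite{AF,BD1}. For general $M$, the closest result we know is that of Belletti and Detcherry \cite{BD2}: for any pants decomposition of $\partial M$, the module $\CS_\BK(M)$ becomes finite-dimensional after tensoring with the field $\BK(c_1,\dots,c_d)$. Finite generation does not follow from this, and it depends on the choice of curves. It fails, for instance, for the meridian of a solid torus.

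\subsection{Results}
We prove the conjecture, together with its classical counterpart.

\begin{thm}\label{thm.main1}
Let $M$ be a compact connected oriented 3-manifold. There is a pants decomposition $c_1,\dots,c_d$ of $\partial M$ such that

(a) $\CS_\BK(M)$ is a finitely generated $\BK[c_1,\dots,c_d]$-module, and

(b) as a function on $\Hom(\pi_1(M),SL_2(\BC))$, the trace of any loop in $\partial M$ is integral over the $\BC$-algebra generated by the traces of $c_1,\dots,c_d$.
\end{thm}

\begin{remark}
In \cite{BD1} the ground field is $\BQ(t)$. This makes no difference, since a set of links spans the skein module over $\BQ(t)$ if and only if it does so over $\BC(t)$. The disconnected case follows by taking tensor products.
\end{remark}

The curves are supplied by a relative version of the following statement, which does not involve skein theory.

\begin{thm}\label{thm.main2}
Let $H$ be a compact connected oriented 3-manifold whose boundary is connected and has genus at least $2$. Then $\partial H$ has a pants decomposition $\cC$ with the following property. If $\pi_1(H)$ acts on a tree without inversions and each curve of $\cC$ fixes a vertex, then $\pi_1(\partial H)$ fixes a vertex.
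\end{thm}

Although Theorem \ref{thm.main1} concerns generic $t$, its proof rests on the central elements and the Chebyshev homomorphism at roots of 1. These were found by Bonahon and Wong \cite{BW} and were obtained by skein theory, for arbitrary 3-manifolds, by L\^e \cite{Le1}. From \cite{Le1} we take the idea of playing centrality against a filtration by intersection numbers, on whose quotients curves act in a simple way. We filter the skein module of a handlebody by intersections with a pants decomposition. The Chebyshev homomorphism converts a monic relation among traces into a central operator which kills the whole module, and this forces quotients of high degree to vanish at a root of 1. A generic freeness statement carries the vanishing back to $\BK$.

Several other ingredients have earlier sources. Leading terms in Dehn--Thurston coordinates were used for skein algebras in \cite{PS2,FKL}, and a Heegaard splitting with an adapted pants decomposition is also the starting point of \cite{BD2}. Studying a generic algebra through the large centers of its specializations is familiar for Weyl algebras \cite{Ts,BK}. Theorem \ref{thm.main2} uses Culler--Shalen theory \cite{CS} and a variant of Hatcher's theorem on boundary slopes \cite{Ha}, which we prove with normal surfaces in the manner of Jaco and Sedgwick \cite{JS}. Sequences of pants moves were used by Agol \cite{Ag} to construct small 3-manifolds. Theorem \ref{thm.JR} is used once, in the last section.

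\subsection{Plan of the paper}
Section \ref{sec.1} collects the facts we need about the Chebyshev homomorphism and about trees. In Section \ref{sec.2} we introduce the filtration and prove generic freeness. Section \ref{sec.3} deduces finite generation from integrality of traces. Sections \ref{sec.4} and \ref{sec.5} construct the pants decomposition and prove Theorem \ref{thm.main2}. The proof of Theorem \ref{thm.main1} is in Section \ref{sec.6}.

\section{Ground ring, Chebyshev homomorphism, and trees}\label{sec.1}

\subsection{Ground ring}
We write $\BN=\{0,1,2,\dots\}$. For $\xi\in\BC^\times$ let $\CS_\xi(M)=\CS(M)/(t-\xi)\CS(M)$. We will use Grothendieck's generic freeness lemma \cite[Theorem 14.4]{Ei} in the following form. If $V$ is a finitely generated module over a finitely generated commutative $R$-algebra, then $V[f^{-1}]$ is free over $R[f^{-1}]$ for some non-zero $f\in R$.

\subsection{Trace functions}\label{sec.trace}
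For compact connected $M$ let $\Rep(M)=\Hom(\pi_1(M),SL_2(\BC))$. A loop $\gamma$ in $M$ defines a function $\tr\gamma$ on $\Rep(M)$. Disjoint union of links makes $\CS_{-1}(M)$ a commutative algebra. By \cite{Bu,PS1}, sending each knot $\gamma$ to $-\tr\gamma$ defines an algebra homomorphism from $\CS_{-1}(M)$ to the functions on $\Rep(M)$, and every element of its kernel is nilpotent.

\subsection{Chebyshev homomorphism}
Let $T_N(z)$ be the monic polynomial of degree $N$ with $T_N(u+u^{-1})=u^N+u^{-N}$. For a framed link $L$, the skein $T_N(L)$ is obtained by substituting each component into $T_N$, the power $z^j$ standing for $j$ parallel copies. The following is a special case of \cite[Theorems 1 and 2]{Le1}; see also \cite{BW}.

\begin{theorem}\label{thm.Ch}
Let $\xi$ be a root of 1 of order $2N$, with $N$ odd. For every oriented 3-manifold $M$ there is a $\BC$-linear map $\Ch:\CS_{-1}(M)\to\CS_\xi(M)$ with $\Ch(L)=T_N(L)$ for all framed links $L$. For a surface $\Sigma$, the map $\Ch:\CS_{-1}(\Sigma)\to\CS_\xi(\Sigma)$ is an algebra homomorphism with central image.
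\end{theorem}

If $H$ is a handlebody, every link in $H$ can be pushed into a collar of $\partial H$. Hence $\CS(H)=\CS(\partial H)\cdot\emptyset$.

\begin{corollary}\label{cor.kill}
Let $H$ be a handlebody and let $\xi$ be as above. If $a\in\CS_{-1}(\partial H)$ satisfies $a\cdot\emptyset=0$ in $\CS_{-1}(H)$, then $\Ch(a)$ acts by $0$ on all of $\CS_\xi(H)$.
\end{corollary}

\begin{proof}
For $b\in\CS_\xi(\partial H)$, centrality gives $\Ch(a)\,b\cdot\emptyset=b\,\Ch(a)\cdot\emptyset=b\cdot\Ch(a\cdot\emptyset)=0$.
\end{proof}

\subsection{Trees}
All trees are simplicial, and all actions on them are without inversions. An element or a subgroup is {\em elliptic} if it fixes a vertex. The following facts are standard; see \cite[I.6.5 and II.1]{Se}.

\begin{lemma}\label{lem.trees}
(a) If $a$, $b$ and $ab$ are elliptic, then so is the subgroup $\langle a,b\rangle$.

(b) A finitely generated subgroup all of whose elements are elliptic is elliptic.

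(c) If any two of three subgroups have a common fixed vertex, then all three do.

(d) If $O$ is a discrete valuation ring with fraction field $\BF$, then $SL_2(\BF)$ acts on a tree in such a way that an element is elliptic if and only if its trace is in $O$.
\end{lemma}

\section{Filtration by a pants decomposition}\label{sec.2}

In this section $\Sigma$ is a closed connected oriented surface of genus at least 2, with a pants decomposition $c_1,\dots,c_r$. We regard $\Sigma$ as a union of disjoint pairs of pants and of annuli $A_i$ with cores $c_i$. A {\em multicurve} is a collection of disjoint non-trivial simple closed curves, possibly empty, considered up to isotopy. Multicurves form an $R$-basis of $\CS(\Sigma)$, see \cite{Pr,PS2}.

\subsection{Types of multicurves}
The {\em type} of a multicurve is the vector $n\in\BN^r$ of its geometric intersection numbers with $c_1,\dots,c_r$. Let $\Gamma$ be the set of types. It consists of the vectors whose sum over the three boundary circles of each pair of pants is even. Put $\supp n=\{i\mid n_i>0\}$. We call a multicurve {\em reduced} if none of its components is isotopic to one of the $c_i$.

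Up to isotopy, a pair of pants has four maximal systems of disjoint, non-parallel essential arcs. One consists of the three arcs joining distinct boundary circles. If $a,b,c$ are the numbers of endpoints on the three circles, these arcs occur with multiplicities
$$(a+b-c)/2,\quad (b+c-a)/2,\quad (c+a-b)/2.$$
Each of the other systems consists of the three arcs issuing from one boundary circle. When this circle is the first one, the multiplicities are $(a-b-c)/2$, $b$ and $c$.

Let $\sigma$ be a choice of one maximal system in each pair of pants. The formulas above give linear functions of $n$, which we call the {\em $\sigma$-multiplicities}. Let $\Gamma_\sigma$ be the set of $n\in\BZ^r$ whose $\sigma$-multiplicities are all in $\BN$. Then $\Gamma$ is the union of the finitely many monoids $\Gamma_\sigma$. A multicurve whose type is in $\Gamma_\sigma$ can be arranged to meet the pairs of pants in parallel copies of the arcs of $\sigma$.

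Suppose $n_i>0$. A multicurve of type $n$ meets $A_i$ in $n_i$ disjoint arcs running across $A_i$. When their endpoints are fixed, these arcs are determined by their {\em total winding}, the sum of their angular displacements. The {\em fractional twist} $u_i$ keeps the endpoints and adds one full turn to the total winding. Thus $u_i^{n_i}$ is a Dehn twist.

Fix a reduced multicurve of type $n$. By the Dehn--Thurston theorem \cite[Section 1.2]{PH}, every multicurve of type $n$ is obtained from it in exactly one way by applying powers $u_i^{k_i}$, with $k_i\in\BZ$ for $i\in\supp n$, and adding $k_j\ge0$ copies of $c_j$ for $j\notin\supp n$.

\subsection{The filtration and the operators $v_i$}
Fix a well-ordering $\prec$ of $\BN^r$ such that $n\prec m$ implies $n+k\prec m+k$. Such an ordering refines the coordinatewise partial order. Let $\cF_n$ and $\cF_{\prec n}$ be the $R$-spans of the multicurves of type $\preceq n$ and $\prec n$, respectively. A link diagram meeting each $c_i$ in at most $n_i$ points belongs to $\cF_n$. Hence $\cF_n\cF_m\subset\cF_{n+m}$, and we have a graded algebra
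$$G=\bigoplus_{n\in\Gamma}G_n,\qquad G_n=\cF_n/\cF_{\prec n},\qquad G_0=R[c_1,\dots,c_r].$$
The multicurves of type $n$ form a basis of $G_n$. For $i\in\supp n$ define an operator on $G_n$ by $v_i=t^{-n_i}u_i$. By the previous subsection, $G_n$ is free of rank one over the commutative ring
$$\Lambda_n=R\big[\,v_i^{\pm1}\ (i\in\supp n),\ \ c_j\ (j\notin\supp n)\,\big],$$
and any reduced multicurve of type $n$ is a generator. The ring $\Lambda_n$ depends only on $\supp n$.

The next lemma is the version with $n_i$ strands of the formula $z\bullet e=t\mathfrak u+t^{-1}\mathfrak u^{-1}$ of \cite{Le1}; compare \cite{BD2}.

\begin{lemma}\label{lem.c}
With the appropriate choice of the direction of twisting, for $x\in G_n$ and $i\in\supp n$ one has
\begin{align}
c_i\,x&=(t^{2n_i}v_i+t^{-2n_i}v_i^{-1})\,x, \label{eq.left}\\
x\,c_i&=(v_i+v_i^{-1})\,x. \label{eq.right}
\end{align}
In particular, $G_n$ is finitely generated as a left $G_0$-module.
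\end{lemma}

\begin{proof}
Let $x$ be a multicurve. The diagram of $c_i\,x$ has $n_i$ crossings. If two consecutive crossings are smoothed differently, the result contains an arc in $A_i$ with both ends on the same side, so it lies in $\cF_{\prec n}$. The two remaining smoothings give $t^{n_i}u_ix+t^{-n_i}u_i^{-1}x$. For $x\,c_i$ the two coefficients are interchanged. This proves \eqref{eq.left} and \eqref{eq.right}. By \eqref{eq.left}, the operators $v_i^{\pm1}$ satisfy monic quadratic equations over the left action of $G_0$, which gives the last statement.
\end{proof}

\begin{lemma}\label{lem.prod}
Suppose $m,n\in\Gamma_\sigma$ and $\supp m\subset\supp n$. Let $\gamma$ be a reduced multicurve of type $m$.

(a) Left multiplication by $\gamma$ is a $\Lambda_n$-linear isomorphism $G_n\to G_{n+m}$.

(b) For $i\in\supp m$, replacing $\gamma$ by $u_i^{\pm1}\gamma$ multiplies this isomorphism by $v_i^{\pm1}$ and by a power of $t$.
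\end{lemma}

\begin{proof}
Let $\delta$ be a multicurve of type $n$. Since both types are in $\Gamma_\sigma$, we can make $\gamma$ and $\delta$ disjoint in the pairs of pants, in a position there which depends only on $m$ and $n$. All crossings of $\gamma\delta$ then lie in the annuli $A_i$ with $i\in\supp m$. We may assume that all strands in these annuli are transverse to the circles parallel to the core, and that each such circle contains at most one crossing.

At each crossing exactly one smoothing keeps the strands transverse to these circles. The other smoothing lowers the number of intersections with one circle by 2, so it contributes only to $\cF_{\prec n+m}$. Hence in $G_{n+m}$ the product $\gamma\delta$ is a power of $t$ times a single multicurve $\gamma*\delta$. In every annulus, the total winding of $\gamma*\delta$ is the sum of those of $\gamma$ and $\delta$. Therefore
\begin{equation}\label{eq.star}
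\gamma*(u_i\delta)=u_i(\gamma*\delta)\quad(i\in\supp n),\qquad (u_i\gamma)*\delta=u_i(\gamma*\delta)\quad(i\in\supp m).
\end{equation}
Components of $\delta$ parallel to a curve $c_j$ with $j\notin\supp n$ are not affected. It follows that $\delta\mapsto\gamma*\delta$ is a bijection between the bases of $G_n$ and $G_{n+m}$, and that multiplication by $\gamma$ commutes with these $c_j$.

For $i\in\supp n$, associativity and \eqref{eq.right} give
$$\gamma\,(v_i\delta)+\gamma\,(v_i^{-1}\delta)=v_i(\gamma\delta)+v_i^{-1}(\gamma\delta).$$
On each side the first term is a multiple of $u_i(\gamma*\delta)$, and the second is a multiple of the different basis element $u_i^{-1}(\gamma*\delta)$. Hence $\gamma\,(v_i\delta)=v_i(\gamma\delta)$. This proves (a).

By (a), it is enough to check (b) on one reduced multicurve $\delta$. There it is the second identity of \eqref{eq.star}.
\end{proof}

\subsection{Chains}

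\begin{definition}
A {\em chain} is a sequence $n^0,n^1,\dots$ in one $\Gamma_\sigma$ along which each $\sigma$-multiplicity is either constant, or positive and strictly increasing.
\end{definition}

Every infinite sequence in $\Gamma$ has a subsequence which is a chain, because there are finitely many $\sigma$ and each has finitely many multiplicities.

Each coordinate $n_i$ is a sum of multiplicities, so along a chain it is also either constant, or positive and strictly increasing. Let $E$ be the set of indices of the increasing coordinates. All the $n^k$ have the same support, this support contains $E$, and each difference $n^{k+1}-n^k$ is an element of $\Gamma_\sigma$ with support $E$.

\begin{lemma}\label{lem.chain}
Let $I=\bigoplus I_n$ be a graded left ideal of $G$, and let $(n^k)$ be a chain. For all large $k$, the $R$-modules $G_{n^k}/I_{n^k}$ are isomorphic to one another.
\end{lemma}

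\begin{proof}
Write $n=n^0$ and $\Lambda=\Lambda_n$. Choose a reduced multicurve $\gamma_k$ of type $n^{k+1}-n^k$ for each $k$. By Lemma \ref{lem.prod}(a), multiplication by the $\gamma_k$ identifies all the $G_{n^k}$ with $G_n\cong\Lambda$ as $\Lambda$-modules. Let $I^{(k)}\subset\Lambda$ be the $R$-submodule corresponding to $I_{n^k}$.

Let $B\subset\Lambda$ be the $R$-subalgebra generated by
$$v_i^{\pm1}\ \ (i\in E),\qquad t^{2n_i}v_i+t^{-2n_i}v_i^{-1}\ \ (i\in\supp n\setminus E),\qquad c_j\ \ (j\notin\supp n).$$
Then $B$ is Noetherian and $\Lambda$ is a finitely generated $B$-module. We claim that
\begin{equation}\label{eq.incl}
B\,I^{(k)}\subset I^{(k+1)}.
\end{equation}
Indeed, multiply $I_{n^k}$ on the left by the fractional twists of $\gamma_k$. By Lemma \ref{lem.prod}(b), this shows that $I^{(k+1)}$ contains the product of $I^{(k)}$ with any monomial in the $v_i^{\pm1}$, $i\in E$. The remaining generators of $B$ preserve $I^{(k+1)}$, since they act as left multiplication by the curves $c_i$ with $i\notin E$. Here we use \eqref{eq.left} and the equality $n_i^{k+1}=n_i$ for $i\notin E$.

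By \eqref{eq.incl}, the $B$-submodules $B\,I^{(k)}$ of $\Lambda$ increase with $k$, so they stabilize. Since $B\,I^{(k)}\subset I^{(k+1)}\subset B\,I^{(k+1)}$, the $I^{(k)}$ stabilize too.
\end{proof}

\subsection{Generic freeness}
Suppose now that $\Sigma$ bounds a handlebody $H$. The submodules $\cF_n\cdot\emptyset$ exhaust $\CS(H)$ and are stable under $c_1,\dots,c_r$. Put
$$Q_n=(\cF_n\cdot\emptyset)/(\cF_{\prec n}\cdot\emptyset).$$
Then $\bigoplus Q_n$ is a cyclic graded left $G$-module, so $Q_n=G_n/I_n$ for a graded left ideal $I$. By Lemma \ref{lem.c}, each $Q_n$ is finitely generated over $R[c_1,\dots,c_r]$.

\begin{proposition}\label{prop.free}
There is a non-zero $f\in R$ such that, for every $\xi\in\BC^\times$ with $f(\xi)\ne0$ and every $n\in\Gamma$, the following are equivalent.

(i) $Q_n\otimes_R\BK=0$.

(ii) $\cF_n\cdot\emptyset$ and $\cF_{\prec n}\cdot\emptyset$ have the same image in $\CS_\xi(H)$.
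\end{proposition}

\begin{proof}
The $R$-modules $Q_n$ fall into finitely many isomorphism classes. Otherwise there would be an infinite sequence of pairwise non-isomorphic ones, and a chain extracted from it would contradict Lemma \ref{lem.chain}. Applying generic freeness to one module in each class, we find a single $f\neq0$ such that every $Q_n[f^{-1}]$ is free over $R[f^{-1}]$.

For each $n$, lift a basis of $Q_n[f^{-1}]$ to a subset $X_n$ of $(\cF_n\cdot\emptyset)[f^{-1}]$. By induction along the well-ordering, $\bigcup_{m\preceq n}X_m$ is a basis of $(\cF_n\cdot\emptyset)[f^{-1}]$. So the union of all the $X_n$ is a basis of $\CS(H)[f^{-1}]$, and when $f(\xi)\ne0$ it specializes to a basis of $\CS_\xi(H)$. Both (i) and (ii) now say that $X_n$ is empty.
\end{proof}

\section{Skein module of a handlebody at a root of 1}\label{sec.3}

We keep the handlebody $H$ and the pants decomposition $c_1,\dots,c_r$ of $\Sigma=\partial H$. Call a loop {\em integral} if its trace, as a function on $\Rep(H)$, is integral over $\BC[\tr c_1,\dots,\tr c_r]$.

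\subsection{A central operator}

\begin{lemma}\label{lem.op}
Let $\gamma$ be a non-empty reduced multicurve of type $m$ whose components are all integral. Let $\xi$ have order $2N$, with $N$ odd. There is an integer $e\ge1$ such that some element of $\CS_\xi(\Sigma)$ of the form
$$\gamma^{e}+(\text{a linear combination of multicurves of type}\prec e\,m)$$
acts by $0$ on $\CS_\xi(H)$.
\end{lemma}

\begin{proof}
A product of integral functions is integral. So there is a monic polynomial
$$p(z)=z^\ell+\sum_{j<\ell}a_j(c_1,\dots,c_r)\,z^j$$
over $\BC[c_1,\dots,c_r]$ such that $p(\gamma)\cdot\emptyset\in\CS_{-1}(H)$ gives the zero function on $\Rep(H)$. The map $a\mapsto a\cdot\emptyset$ from $\CS_{-1}(\Sigma)$ to $\CS_{-1}(H)$ is an algebra homomorphism. By Section \ref{sec.trace}, after replacing $p$ by a power we may assume $p(\gamma)\cdot\emptyset=0$. By Theorem \ref{thm.Ch} and Corollary \ref{cor.kill}, the element
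$$\Ch(p(\gamma))=T_N(\gamma)^\ell+\sum_{j<\ell}a_j\big(T_N(c_1),\dots,T_N(c_r)\big)\,T_N(\gamma)^j$$
acts by 0 on $\CS_\xi(H)$. Since $\gamma$ is reduced, each of its components has non-zero type. Hence $T_N(\gamma)-\gamma^N$ is a combination of multicurves of type $\prec Nm$. The $c_i$ have type 0, so $\Ch(p(\gamma))$ has the required form with $e=N\ell$.
\end{proof}

\subsection{From integrality to finite generation}
Fix a subset $J\subset\{1,\dots,r\}$, and put $h(n)=\sum_{i\notin J}n_i$. Let $V_k\subset\CS_\BK(H)$ be the $\BK$-span of the elements $\gamma\cdot\emptyset$, where $\gamma$ runs over the multicurves whose type $n$ satisfies $h(n)\le k$. The $V_k$ exhaust $\CS_\BK(H)$. Each of them is stable under all multicurves disjoint from $\bigcup_{i\notin J}c_i$, and in particular under $c_1,\dots,c_r$.

\begin{proposition}\label{prop.main1}
Suppose every simple closed curve on $\Sigma$ disjoint from $\bigcup_{i\notin J}c_i$ is integral. Then each $V_k$ is a finitely generated $\BK[c_1,\dots,c_r]$-module.
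\end{proposition}

\begin{proof}
Choose the ordering $\prec$ which compares $h(n)$ first and breaks ties lexicographically. The types with $h(n)\le k$ form an initial segment of $\Gamma$. Thus $V_k$ has a well-ordered filtration by $\BK[c_1,\dots,c_r]$-submodules, whose quotients are the finitely generated modules $Q_n\otimes\BK$ with $h(n)\le k$. It is enough to show that only finitely many of these are non-zero.

Suppose not. Then there is a chain $n^0,n^1,\dots$ of distinct elements of some $\Gamma_\sigma$ such that $h(n^l)\le k$ and $Q_{n^l}\otimes\BK\ne0$ for all $l$. Its set $E$ of increasing coordinates is non-empty. It is contained in $J$, because $h$ is bounded along the chain. Let $\gamma$ be a reduced multicurve of type $m=n^1-n^0$. Since $\supp m=E\subset J$, the components of $\gamma$ are integral.

Let $f$ be as in Proposition \ref{prop.free}. Choose a root of unity $\xi$ of order $2N$, with $N$ odd, such that $f(\xi)\ne0$. Let $e$ be given by Lemma \ref{lem.op}.

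A $\sigma$-multiplicity which is non-zero on $m$ tends to infinity along the chain. So we can fix $l$ such that every $\sigma$-multiplicity of $n'=n^l-e\,m$ is at least as large as the corresponding one of $n^0$. Then $n'\in\Gamma_\sigma$ and $\supp n'\supset E$. Applying Lemma \ref{lem.prod}(a) $e$ times, we get $G_{n^l}=\gamma^eG_{n'}$. In other words,
$$\cF_{n^l}=\gamma^e\,\cF_{n'}+\cF_{\prec n^l}.$$
By Lemma \ref{lem.op}, $\gamma^e$ acts on $\CS_\xi(H)$ in the same way as an element of $\cF_{\prec em}$. Hence $\cF_{n^l}\cdot\emptyset$ and $\cF_{\prec n^l}\cdot\emptyset$ have the same image in $\CS_\xi(H)$. Proposition \ref{prop.free} gives $Q_{n^l}\otimes\BK=0$, a contradiction.
\end{proof}

\begin{remark}
The degree $n^l$ in which the relation is used grows with the order of $\xi$. This is why we need a single $f$ which works in all degrees.
\end{remark}

\section{One-holed torus and four-holed sphere}\label{sec.4}

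In this section and the next, $H$ is any compact connected oriented 3-manifold whose boundary $\Sigma$ is connected and has genus at least 2.

\subsection{Control}
Let $\cC$ be a pants decomposition of $\Sigma$. A {\em piece} of $\cC$ is a component $W$ of the surface obtained by cutting $\Sigma$ along some of the curves of $\cC$, possibly none. Its {\em complexity} is the number of curves of $\cC$ in its interior. Given an action of $\pi_1(H)$ on a tree, we say that $W$ is elliptic if the image of $\pi_1(W)$ is. We use the same word for curves. Base points do not matter here, since ellipticity is invariant under conjugation.

\begin{definition}
A pants decomposition {\em controls} a curve or a connected subsurface $W$ if $W$ is elliptic for every action of $\pi_1(H)$ on a tree for which all curves of the pants decomposition are elliptic.
\end{definition}

By Lemma \ref{lem.trees}(a), a pants decomposition controls each of its pairs of pants. A piece $Y$ of complexity 1 is a one-holed torus or a four-holed sphere. A {\em slope} in $Y$ is an isotopy class of simple closed curves which are neither trivial nor parallel to a component of $\partial Y$. Disjoint curves cannot represent different slopes.

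\begin{proposition}\label{prop.slope}
Let $c\in\cC$, let $\cC_0=\cC\setminus\{c\}$, and let $Y$ be the piece of complexity 1 with $c$ in its interior. For all but finitely many slopes $s$ in $Y$, the pants decomposition $\cC_0\cup\{s\}$ controls $Y$.
\end{proposition}

We will show that each exceptional slope occurs in the boundary of a normal surface in one fixed triangulation, and that only finitely many slopes occur in this way.

\subsection{The triangulation}
The components of $\Sigma\setminus\cC_0$ are thrice-punctured spheres and the interior of $Y$. Give them their standard ideal triangulations. A thrice-punctured sphere is the double of a triangle, a once-punctured torus has two triangles, and a four-punctured sphere is the boundary of a tetrahedron.

Now put one vertex on each curve of $\cC_0$. On each side of that curve, choose an ideal edge running into it, and thicken this edge to a {\em thin} triangle whose third side is the curve. The result is a triangulation of $\Sigma$, not necessarily simplicial, in which each curve of $\cC_0$ is an edge. Normal multicurves missing $\cC_0$ correspond to normal multicurves in the ideal triangulations. In particular, they have no trivial components, and they meet the ideal edges minimally.

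Extend this triangulation over $H$. For example, one can triangulate the complement of a collar $\Sigma\times[0,1]$ so that it induces the second barycentric subdivision on the inner copy of $\Sigma$, and then triangulate the collar by coning its squares and its prisms.

\subsection{Normal surfaces from trees}

\begin{lemma}\label{lem.normal}
If $\cC_0\cup\{s\}$ does not control $Y$, there is a normal surface $S\subset H$, disjoint from $\cC_0$, such that $\partial S\cap Y$ has a component of slope $s$.
\end{lemma}

\begin{proof}
Take an action for which the curves of $\cC_0\cup\{s\}$ are elliptic and $Y$ is not. Remove from $\Sigma$ small annuli around these curves. The remaining pairs of pants are elliptic. So there is an equivariant map from the universal cover of $H$ to the tree which sends each lift of each of these pairs of pants to a vertex. As in \cite{CS}, make the map transverse to the midpoints of the edges. The preimage of the midpoints descends to a compact properly embedded surface $S\subset H$ such that
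\begin{equation}\label{eq.loops}
\text{every loop in $H$ disjoint from $S$ is elliptic.}
\end{equation}
The boundary of $S$ lies in the annuli, so after an isotopy it misses $\cC_0\cup\{s\}$.

Any surface which misses $\cC_0$ and satisfies \eqref{eq.loops} has a boundary component representing a slope in $Y$. Otherwise every loop in $Y$ could be homotoped off the surface, and $Y$ would be elliptic by Lemma \ref{lem.trees}(b). For our $S$, this slope must be $s$.

Apply the normalization procedure to $S$, see \cite[Section 3.3]{Mat}. It consists of isotopies, compressions, boundary compressions along subarcs of edges which the surface meets, and deletions of spheres and disks cutting off balls that contain no other component. The surface stays disjoint from the edges $\cC_0$ throughout.

Each step preserves \eqref{eq.loops}. This is clear for isotopies and deletions. After a compression or a boundary compression, the old surface is recovered up to isotopy by attaching a thin tube or band along an arc. A loop missing the new surface can be perturbed to miss this arc, and then it misses the old surface.

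Thus at every stage the boundary contains a slope in $Y$. The boundaries at two consecutive stages can be made disjoint in $Y$, so this slope is always $s$.
\end{proof}

\subsection{A skew form}
Let $x$ and $y$ be functions on the set of edges. For an oriented triangle $\Delta$ with sides $a,b,c$ in cyclic order, put
$$\omega_\Delta(x,y)=\det\begin{pmatrix}1&1&1\\ x_a&x_b&x_c\\ y_a&y_b&y_c\end{pmatrix}.$$
Reversing the orientation of $\Delta$ changes the sign. For a triangulated oriented surface $Z$, let $\omega_Z$ be the sum of $\omega_\Delta$ over its triangles. The {\em weight} of a normal curve or surface is the function giving its number of intersections with each edge.

\begin{lemma}\label{lem.omega}
(a) On the boundary of a tetrahedron, the weight of the curve around a vertex is in the kernel of $\omega$.

(b) Fix one quadrilateral type in each tetrahedron of $H$. If $x,y$ are the weights of two normal surfaces which use no other quadrilateral types, then $\omega_\Sigma(x,y)=0$.
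\end{lemma}

\begin{proof}
(a) Number the vertices $0,1,2,3$, and let $x$ be the weight of the curve around $0$. The oriented face $0ij$ contributes $y_{0i}-y_{0j}$ to $\omega(x,y)$, and the three such terms add up to $0$. The face $123$ contributes $0$.

(b) On each tetrahedron, $x$ and $y$ are multiples of the same quadrilateral weight, modulo the weights in (a). So $\omega(x,y)=0$ on the boundary of each tetrahedron. Sum over all tetrahedra. Each interior triangle occurs twice, with opposite orientations, and what remains is $\omega_\Sigma(x,y)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop.slope}}
A slope $s$ in $Y$ has a triple of weights $w(s)$. In the one-holed torus these are its weights on the three ideal edges. In the four-holed sphere $s$ has equal weights on opposite edges, and $w(s)$ lists the weights on the three pairs. In suitable coordinates,
$$w(p/q)=(|p|,|q|,|p-q|).$$
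Hence distinct slopes span distinct rays in the boundary of the convex cone defined by the triangle inequalities. The vector $\mathbf 1=(1,1,1)$ is in the interior of this cone.

Let $S,S'$ be normal surfaces which miss $\cC_0$ and are as in Lemma \ref{lem.omega}(b). Suppose that, apart from boundary-parallel curves, $\partial S\cap Y$ consists of $k\ge1$ copies of a slope $s$, and $\partial S'\cap Y$ consists of $k'\ge1$ copies of a slope $s'$. We compute $\omega_\Sigma$ on the weights of $S$ and $S'$.

On a thin triangle both weights have the form $(0,a,a)$, so its contribution is 0. The two triangles of a thrice-punctured sphere carry the same weights in opposite cyclic orders, so their contributions cancel. On $Y$ the boundary-parallel curves can be ignored. For the torus this is because their weight is $(2,2,2)$, and for the sphere it follows from Lemma \ref{lem.omega}(a). Finally, the three entries of $w$ occur in the same cyclic order around every ideal triangle of $Y$. Therefore Lemma \ref{lem.omega}(b) gives
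$$\nu\,k\,k'\,\det\big(\mathbf 1,w(s),w(s')\big)=0,$$
where $\nu\in\{2,4\}$ is the number of these triangles.

So $w(s')$ lies in the plane spanned by $\mathbf 1$ and $w(s)$. This plane meets the boundary of the cone in exactly two rays. Thus each choice of quadrilateral types accounts for at most two slopes. There are finitely many choices, and the proposition follows from Lemma \ref{lem.normal}.\qed

\section{Pieces of higher complexity}\label{sec.5}

\subsection{Modifying a pants decomposition}
Let $W$ be a piece of $\cC$. A {\em modification of $\cC$ inside $W$} is a pants decomposition obtained by replacing the curves of $\cC$ in the interior of $W$ with other curves in the interior of $W$.

If a modification $\cC'$ inside $W$ controls $W$, then it controls every curve of $\cC$. Consequently,
\begin{equation}\label{eq.keep}
\text{$\cC'$ controls everything that $\cC$ controls.}
\end{equation}
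Thus control of a subsurface, once gained, survives all later modifications of this kind. This remains so even when the subsurface is no longer a piece.

\begin{proposition}\label{prop.main2}
For every pants decomposition $\cC$ and every piece $W$ of $\cC$, some modification of $\cC$ inside $W$ controls $W$.
\end{proposition}

\begin{proof}
We use induction on the complexity of $W$. In complexity 0 nothing has to be changed, and complexity 1 is Proposition \ref{prop.slope}. Assume the complexity is at least 2. Each modification below takes place inside a smaller piece and controls that piece, so \eqref{eq.keep} applies at every step.

\medskip
Case 1: $W$ has genus 0. The graph dual to the pants decomposition of $W$ is a tree. A leaf of this tree is a pair of pants $\Pi\subset W$ with just one boundary curve $c$ in the interior of $W$. Let $W'$ be the piece of $W$ on the other side of $c$. We make three changes.

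First, by induction, modify inside $W'$ so as to control $W'$.

Second, consider the piece of complexity 1 with $c$ in its interior, which is a four-holed sphere. It has infinitely many slopes whose intersection number with $c$ is 2. By Proposition \ref{prop.slope}, we can replace $c$ by one of them, $s$, so as to control this piece.

Third, $s$ cuts $W$ into two pieces $W_1,W_2$ of smaller complexity. Modify inside each of them so as to control it.

The resulting pants decomposition controls $W'$, $W_1$ and $W_2$. The single arc $s\cap W'$ cuts $W'$ into the two connected surfaces $U_i=W'\cap W_i$. Take a base point on this arc, and consider the subgroups
$$\pi_1(U_1),\qquad\pi_1(U_2),\qquad\langle s\rangle$$
of $\pi_1(W)$. The first two generate $\pi_1(W')$. The arc $s\cap\Pi$ separates the two boundary circles of $\Pi$ other than $c$, so $W$ deformation retracts onto $W'\cup s$. Hence the three subgroups generate $\pi_1(W)$. Any two of them lie together in one of $\pi_1(W')$, $\pi_1(W_1)$, $\pi_1(W_2)$. By Lemma \ref{lem.trees}(c), $W$ is controlled.

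\medskip
Case 2: $W$ has positive genus. Then some curve $\al\in\cC$ is non-separating in $W$. Let $W_\al$ be the piece obtained by cutting $W$ along $\al$, and let $\al_+,\al_-$ be its two new boundary circles. By induction, modify inside $W_\al$ so as to control $W_\al$.

Next we arrange that $\al_+$ and $\al_-$ lie on the same pair of pants. If they do not, join their pairs of pants by a shortest path in the dual graph of $W_\al$. The first curve crossed by this path lies in the interior of a four-holed sphere. Two of the boundary circles of this sphere are $\al_+$ and the next curve crossed by the path, the latter being replaced by $\al_-$ when the path has length 1. Infinitely many slopes cut off a pair of pants containing these two circles. By Proposition \ref{prop.slope}, we can replace the first curve by one of these slopes so as to control the four-holed sphere. This shortens the path, and we repeat until its length is 0.

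Now $\al$ lies in the interior of a piece $Y\subset W$ which is a one-holed torus. Since $W$ has complexity at least 2, the other side of $\partial Y$ in $W$ is a piece $W_0$. By Proposition \ref{prop.slope}, we can replace $\al$ by a slope $\beta$ meeting $\al$ once so as to control $Y$. Finally, let $W_\beta$ be the piece obtained by cutting $W$ along $\beta$. By induction, modify inside $W_\beta$ so as to control it.

The resulting pants decomposition controls $W_\al$, $Y$ and $W_\beta$. Take a base point on $\partial Y$, and choose loops $a,b$ generating $\pi_1(Y)$ such that $a$ misses $\al$ and $b$ misses $\beta$. The subgroups
$$\pi_1(W_0),\qquad\langle a\rangle,\qquad\langle b\rangle$$
generate $\pi_1(W)$. Any two of them lie together in one of $\pi_1(W_\al)$, $\pi_1(W_\beta)$, $\pi_1(Y)$. By Lemma \ref{lem.trees}(c), $W$ is controlled.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main2}}
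Apply Proposition \ref{prop.main2} to any pants decomposition of $\Sigma$ and to the piece $W=\Sigma$.\qed

\subsection{From control to integrality}

\begin{lemma}\label{lem.integral}
Suppose $H$ is a handlebody and the pants decomposition $c_1,\dots,c_r$ controls $W$. Then every loop in $W$ is integral in the sense of Section \ref{sec.3}.
\end{lemma}

\begin{proof}
The variety $\Rep(H)$ is a product of copies of $SL_2(\BC)$, so it is irreducible. Let $\BF$ be its function field and let $A=\BC[\tr c_1,\dots,\tr c_r]\subset\BF$. Suppose the trace $\varphi$ of some loop in $W$ is not integral over $A$. Then $\varphi^{-1}$ is not a unit of $A[\varphi^{-1}]$, so it lies in a maximal ideal of this ring. The localization at this ideal is a Noetherian local domain, and $\BF$ is finitely generated over its fraction field. By \cite[Proposition 7.1.7]{EGA}, it is dominated by a discrete valuation ring $O$ with fraction field $\BF$. We have $A\subset O$ and $\varphi\notin O$.

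The tautological representation $\pi_1(H)\to SL_2(\BF)$ gives an action on the tree of Lemma \ref{lem.trees}(d). For this action all the $c_i$ are elliptic and $W$ is not, contrary to the assumption.
\end{proof}

\section{Proof of Theorem \ref{thm.main1}}\label{sec.6}

Filling a boundary sphere with a ball changes neither $\CS(M)$ nor $\pi_1(M)$, and for closed $M$ the theorem is that of \cite{GJS}. So we assume that $\partial M$ has components $\Sigma_1,\dots,\Sigma_b$, with $b\ge1$, all of positive genus.

\subsection{Choice of the curves}
Take a Heegaard splitting $M=H\cup C$. Here $H$ is a handlebody, and $C$ is obtained from a collar $\partial M\times[0,1]$ of $\partial M=\partial M\times\{0\}$ by attaching 1-handles to $\partial M\times\{1\}$. For each $a$, choose a disk $D_a\subset\Sigma_a$ such that the interior of $D_a\times\{1\}$ contains all the feet of 1-handles on $\Sigma_a\times\{1\}$. Then
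$$W_a=\overline{\Sigma_a\setminus D_a}\times\{1\}$$
is a subsurface of $\Sigma=\partial H$.

The 1-handles and the balls $D_a\times[0,1]$ together form a handlebody. After stabilizing the splitting we may assume that it has positive genus, so that $\Sigma$ has genus at least 2. This handlebody is a thickening of a graph with one univalent vertex on each $D_a\times\{0\}$ and all other vertices trivalent. The meridians of the edges of this graph give disjoint curves on $\Sigma$, among them the curves $\partial W_a$. Each of these curves bounds a disk in $C$, and together they cut $\Sigma$ into $W_1,\dots,W_b$ and pairs of pants.

Extend these curves to a pants decomposition of $\Sigma$, and apply Proposition \ref{prop.main2} to $W_1,\dots,W_b$ in turn. By \eqref{eq.keep}, we get a pants decomposition $c_1,\dots,c_r$ of $\Sigma$ which controls every $W_a$. Let $J$ be the set of $i$ such that $c_i$ lies in the interior of some $W_a$. The curves $c_i$ with $i\notin J$ have not been changed, so they bound disks in $C$.

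A non-trivial simple closed curve disjoint from $\bigcup_{i\notin J}c_i$ either lies in some $W_a$ or is parallel to some $c_i$. By Lemma \ref{lem.integral}, it is integral. Hence Proposition \ref{prop.main1} applies, and each $V_k\subset\CS_\BK(H)$ is finitely generated over $\BK[c_1,\dots,c_r]$.

For a multicurve $\gamma$ in $W_1\cup\dots\cup W_b$, let $\bar\gamma$ be its projection to $\partial M$ along the collar. The curves $\bar c_i$ with $i\in J$ are disjoint. Let $\mathcal P$ be a pants decomposition of $\partial M$ which contains, up to isotopy, every non-trivial one among them. We show that $\mathcal P$ has the required properties.

\subsection{Proof of (a)}
The inclusion of $H$ in $M$ induces a map $\iota:\CS_\BK(H)\to\CS_\BK(M)$. It is surjective, because $M$ is obtained from $H$ by attaching 2-handles. For $x\in\CS_\BK(H)$ we have
\begin{align}
\iota(\gamma\cdot x)&=\bar\gamma\cdot\iota(x) &&\text{for a multicurve }\gamma\subset W_1\cup\dots\cup W_b,\label{eq.i1}\\
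\iota(c_i\cdot x)&=-(t^2+t^{-2})\,\iota(x) &&\text{for } i\notin J.\label{eq.i2}
\end{align}
For \eqref{eq.i1}, slide $\gamma$ along the collar. For \eqref{eq.i2}, shrink $c_i$ along its disk in $C$.

By Theorem \ref{thm.JR}, there are finitely many $x_j\in\CS_\BK(H)$ whose images generate $\CS_\BK(M)$ over $\CS_\BK(\partial M)$. Choose $k$ such that $V_k$ contains all the $x_j$. Every multicurve on $\partial M$ can be isotoped off the disks $D_a$, so it has the form $\bar\gamma$. Thus $\CS_\BK(M)$ is spanned by the elements $\bar\gamma\cdot\iota(x_j)=\iota(\gamma\cdot x_j)$. Since $\gamma$ misses the curves $c_i$ with $i\notin J$, we have $\gamma\cdot x_j\in V_k$. Therefore
$$\CS_\BK(M)=\iota(V_k).$$
Take a finite generating set of $V_k$ over $\BK[c_1,\dots,c_r]$. By \eqref{eq.i1} and \eqref{eq.i2}, its image generates $\CS_\BK(M)$ over $\BK[\bar c_i\ (i\in J)]$. Each $\bar c_i$ acts either as a scalar or as a curve of $\mathcal P$. This proves (a).

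\subsection{Proof of (b)}
A loop in $\Sigma_a$ is homotopic in $M$ to a loop in $W_a$. By Lemma \ref{lem.integral}, the trace of the latter satisfies a monic equation over $\BC[\tr c_1,\dots,\tr c_r]$ on $\Rep(H)$. Pull this equation back by the restriction map $\Rep(M)\to\Rep(H)$. On $\Rep(M)$ we have $\tr c_i=2$ for $i\notin J$, and $\tr c_i=\tr\bar c_i$ for $i\in J$. So the coefficients become polynomials in the traces of the curves of $\mathcal P$. This proves (b), and with it Theorem \ref{thm.main1}.\qed

\end{document}
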